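\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bi}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{var}

\title{Stochastic acceleration in hyperbolic Fermi--Ulam Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Fermi--Ulam Models in which the velocity of the wall has one jump per period and the high energy dynamics is hyperbolic. No convexity is assumed, so elliptic islands may be present. For almost every such wall motion we prove that, outside an invariant set of finite measure, almost every orbit is oscillatory and the rescaled speed converges to a reflected Brownian motion. The mean energy grows linearly in time. The same conclusions hold, with no exceptional set, for every dispersing model that is regular at infinity.
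\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}
Fermi \cite{F} proposed that cosmic rays gain their energy in repeated encounters with moving magnetic fields. To test this mechanism in a deterministic system, Ulam \cite{U} let a point mass bounce elastically between a fixed wall and a periodically moving one, and asked whether its average energy grows with time. For very smooth motions KAM theory gives a negative answer \cite{P,LL}. The walls simulated in \cite{U} have discontinuous velocity, and for some of them Zharnitsky \cite{Z} found unbounded orbits. In this paper we find the law of growth of the energy for typical walls with one discontinuity, in the whole range where the high energy dynamics is chaotic.

A \emph{wall motion} is a positive, continuous, $1$-periodic function $\ell$ which is $C^5$ on $[0,1]$. It gives the distance between the walls. Let $z$ be the distance of the particle from the fixed wall and $v$ its velocity. The time one map $F$ of $(0,\ell(0))\times\R$ is defined almost everywhere and preserves the infinite measure $d\mu=dz\,dv$. Put
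\[
\Theta=\int_0^1\ell^{-2}(t)\,dt,\qquad \Delta=\ell(0)\,[\ell'(0^+)-\ell'(0^-)]\,\Theta .
\]
De Simoi and Dolgopyat \cite{DD1} showed that for large energies $F$ is close to the \emph{sawtooth map}
\begin{equation}\label{saw}
(x,p)\mapsto(x',\,p-\Delta x'),\qquad x'=x+p \bmod 1,\quad |x'|<\tfrac12 .
\end{equation}
We call $\ell$ \emph{hyperbolic} if \eqref{saw} is, that is, if $\Delta\notin[0,4]$. For hyperbolic walls they proved that the orbits with $|v|\to\infty$ form a null set. They also proved that a particle launched with a large speed follows a Brownian motion for as long as its speed stays comparable to the initial one. These results say nothing about the particle once it has slowed down. They even allow almost every orbit to be bounded.

In \cite{DD2} the same authors treated \emph{dispersing} walls, those with $\ell''>0$ on $[0,1]$. Under a condition on $\Delta$ called \emph{regularity at infinity} (Definition~\ref{dreg}) they proved ergodicity. Hence almost every orbit is \emph{oscillatory}: $\limsup|v|=\infty$ and $\liminf|v|<\infty$. The rate of growth of the energy was left open \cite[Section 9, Problem (II)]{DD2}.

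We describe this growth through the adiabatic invariant $J(t)=\ell(t)|v(t)|$. Let $x_n$ be the first coordinate of the $n$-th iterate of \eqref{saw}, and set
\[
\sigma^2=\lim_{n\to\infty}\frac{\Delta^2}{n}\int_{\R^2/\Z^2}(x_1+\dots+x_n)^2\,dx\,dp,\qquad D=\frac{2\sigma}{\Theta}.
\]
In all the cases considered below the limit exists and is positive. Let $\beta$ be a standard Brownian motion.

\begin{mydef}\label{ddiff}
A wall motion is \emph{diffusive} if there is an invariant set $B$ with $\mu(B)<\infty$ such that:
\begin{enumerate}
\item[(a)] almost every orbit outside $B$ is oscillatory;
\item[(b)] if the initial condition has a law $\nu\ll\mu$ with $\nu(B)=0$, then $s\mapsto J(Ts)/\sqrt T$ converges in law to $s\mapsto D|\beta_s|$ as $T\to\infty$, uniformly on compact intervals;
\item[(c)] if $\nu$ has a bounded density with bounded support, then
\[
\lim_{t\to\infty}\frac1t\int J(t)^2\,d\nu=D^2\,(1-\nu(B)).
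\]
\end{enumerate}
\end{mydef}

To give a meaning to ``almost every wall'' we use a random series. For each dyadic interval $I\subset[0,1]$ of length $2^{-j}$, $j\ge2$, let $t_I$ be its left endpoint. Fix a smooth function $0\le\chi_I\le1$ which is supported in $I$, equals $1$ at distance at least $|I|^2$ from the complement of $I$, and satisfies $\|\chi_I\|_{C^r}\le C_r4^{jr}$ for all $r$. Let the vectors $\omega_I=(\omega_I^1,\omega_I^2)$ be independent and uniform in $[-1,1]^2$, and put
\[
f_\omega(t)=\sum_{j\ge2}2^{-j^2}\sum_{|I|=2^{-j}}\chi_I(t)\,\big(\omega_I^1+\omega_I^2\,(t-t_I)\big).
\]
The periodic extension of $f_\omega$ is $C^\infty$ on $\R$.

\begin{mthm}
Let $\ell_*$ be continuous, $1$-periodic and $C^5$ on $[0,1]$. For almost every $\omega$, if $\ell_\omega=\ell_*+f_\omega$ is positive and hyperbolic, then it is diffusive.
\end{mthm}

Thus diffusive walls are prevalent among hyperbolic ones in the sense of \cite{HSY}. In particular every hyperbolic wall is a $C^\infty$ limit of diffusive ones. The perturbation is chosen once, and the theorem concerns the resulting deterministic periodic system.

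The set $B$ cannot be omitted. If $\ell'(t_0)=0$ and $-4\ell(t_0)<\ell''(t_0)<0$, an orbit which hits the wall exactly at the times $t_0+\Z$ is elliptic. Under the usual KAM conditions it is surrounded by an island, whatever the value of $\Delta$. For convex walls neither $B$ nor the perturbation is needed.

\begin{thm}\label{tdisp}
Every dispersing wall motion that is regular at infinity is diffusive, and $\mu(B)=0$.
\end{thm}

For example, Ulam's parabola $\ell(t)=1+a(\{t\}-\frac12)^2$ is regular at infinity for all $a>\frac14$ and for all but countably many $a>0$ \cite{DD2}. For these walls the mean energy is asymptotic to $D^2t/(2\ell(t)^2)$, which answers Ulam's question. For $-4<a<-2.78$ the parabola is concave and hyperbolic \cite{DD1}, and the Main Theorem applies to its perturbations.

The difficulty in the Main Theorem is the low energy region. Without convexity there are no invariant cones there. Nothing obvious prevents a passage through this region from exchanging stable and unstable directions, so that each excursion to high energy is determined by the previous ones. We do not analyze the low energy dynamics at all, and use only that it preserves area. We show instead that a fast particle keeps hitting tiny pieces of the wall which it has not touched before. The coefficient of such a piece acts as a new random kick, which the hyperbolicity at high energy amplifies. The main step is to exclude that the particle retraces earlier collision times. Here we use that a piece which is hit twice still has two free parameters, one for the future and one for the past. Finally, each piece affects very few orbits, so that the statistics for a single wall are close to the averaged ones.

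Several ingredients come from earlier work. Random series of this kind are used by Kaloshin and Hunt \cite{KH}. Excluding self-intersections in order to exploit a frozen random field goes back to Kesten and Papanicolaou \cite{KP}; see also \cite{KR}. Amplification of a small noise is the theme of \cite{BXY}, where the noise is renewed at each step; periodic repetitions of random maps are studied in \cite{DFO}. At high energy we use the standard pairs of Chernov and Dolgopyat \cite{CD1}, the inequality of Lasota and Yorke \cite{LY}, and a matching argument in the spirit of \cite{DL}. The closest precedent for a diffusion limit with returns to low energy is the Galton board \cite{CD2}, which is a dispersing system.

Section~\ref{s2} gives the normal form, and Section~\ref{s3} proves loss of memory at high energy. Section~\ref{s4} shows that this loss of memory survives passages through low energies. Section~\ref{s5} deduces a Brownian approximation on long time intervals, and Section~\ref{s6} proves the two theorems. Section~\ref{s7} lists what remains open. Appendix~\ref{app} verifies regularity at infinity for transcendental $\Delta$.

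\medskip
\noindent\textbf{Constants.} The letter $C$ denotes positive constants, not always the same. They are uniform over walls with $\|\ell\|_{C^5}$ and $1/\ell$ bounded and with $\Delta$ close to a fixed value.

\section{Dynamics for large energies}\label{s2}
\subsection{Adiabatic coordinates}
We remove the fixed wall by identifying $(z,v)$ with $(-z,-v)$. The particle then moves in $(-\ell,\ell)$, and on reaching $\pm\ell$ it reappears at $\mp\ell$ with velocity $v\mp2\ell'$. Only these events are called collisions. Put
\[
\theta=\frac1\Theta\int_0^t\ell^{-2},\qquad x=\frac z{2\ell},\qquad p=\frac\Theta2(\ell v-\ell'z).
\]
At a collision $p$ is continuous and $x$ jumps by $\mp1$. Let $X$ be the continuous lift of $x$, and let $\mathsf s(X)$ be $X$ minus the nearest integer. Within a period
\begin{equation}\label{ode}
\frac{dX}{d\theta}=p,\qquad \frac{dp}{d\theta}=-g(\theta)\,\mathsf s(X),\qquad g=\Theta^2\ell^3\ell'' ,
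\end{equation}
and at the end of the period $p$ changes to $p-\Delta x$. So $p$ changes by at most $C$ per period. The measure $\mu$ is a constant multiple of $dx\,dp$, and the high energy region is the part of the strip $|x|<\frac12$ where $p$ is large and positive.

We write $y_s=F^sy$ and call $[s,s+1]$ the \emph{period} $s$. Fix a large $v_*$. The \emph{level} $L(y)$ is the number of collisions in the period ending at $y$ if $|v|\ge v_*$, and it is $0$ otherwise. With $L_s=L(y_s)$ we have
\begin{equation}\label{level}
|L_{s+1}-L_s|\le C,\qquad L_{\lfloor t\rfloor}=\tfrac12\Theta J(t)+O(1).
\end{equation}

\subsection{Normal form}
The next lemma is a version of \cite[Theorem 1]{DD1}. Let $A_\Delta(x,q)=(x+q,\,q-\Delta(x+q))$. The symbol $O_2(\eps)$ stands for a function whose $C^2$ norm is $O(\eps)$.

\begin{lem}\label{lnf}
Let $Y$ be a large integer and $|p-Y|\le5$.
\begin{enumerate}
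\item[(a)] The $r$-th collision of the period starting at $(x,p)$ occurs at
\[
\theta=\frac{r-\frac12-x}{p}+O_2(Y^{-2}).
\]
Between it and the next one, the state at time $\theta$ is $(x+\theta p-r,\,p)+O_2(Y^{-1})$.
\item[(b)] There are maps $G_i$ of $\R^2$ with
\[
\|G_i-A_\Delta\|_{C^2}\le Ci^{-1},\qquad \|G_{i+1}-G_i\|_{C^1}\le Ci^{-3/2},
\]
such that the period contains $i$ collisions exactly when the first coordinate of $G_i(x,p-i)$ is in $(-\frac12,\frac12)$. In that case $F(x,p)=(0,i)+G_i(x,p-i)$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $X$ as the independent variable, and let $q=p-Y$, $\xi=Y\theta-X$. Then \eqref{ode} becomes
\[
\frac{d\xi}{dX}=-\frac qY+O_2(Y^{-2}),\qquad
\frac{dq}{dX}=-\frac{g(X/Y)\,\mathsf s(X)}Y+O_2(Y^{-2}),
\]
where $O_2$ refers to $(\xi,q)$. A primitive of $g(X/Y)\mathsf s(X)$ is bounded. Hence the flow from $X_0$ to $X_1$, with $|X_1-X_0|\le Y+C$, is
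\[
(\xi,q)\mapsto\big(\xi-q(X_1-X_0)/Y,\ q\big)+O_2(Y^{-1}).
\]
This also holds with $X_0,X_1$ counted among the variables, if $\mathsf s$ is continued linearly beyond the unit intervals that contain them. Initially $X_0=x$ and $\xi=-x$. Setting $X_1=r-\frac12$, or solving $X_1+\xi=Y\theta$, gives (a). The case $\theta=1$, $r=Y$, followed by the jump of $p$, defines $G_Y$ on $[-3,3]^2$. We multiply $G_Y-A_\Delta$ by a fixed cutoff equal to $1$ on $[-2,2]^2$.

Let $\mathsf b=(\mathsf s^2-\frac1{12})/2$ be the primitive of $\mathsf s$ with zero mean. Two integrations by parts show that $p^2/2+g\,\mathsf b(X)$ varies by $O(1/Y)$ during the period. Thus
\[
p(\theta)=p(0)+\frac{g(0)\mathsf b(x)-g(\theta)\mathsf b(X)}Y+O(Y^{-2}).
\]
Integrating $d\theta=dX/p$ gives $X(1)=x+p(0)+g(0)\mathsf b(x)/Y+O(Y^{-2})$. So $G_Y=A_\Delta+A^{(1)}/Y+O(Y^{-2})$, with $A^{(1)}$ bounded and independent of $Y$. Hence $G_{Y+1}-G_Y$ is $O(Y^{-2})$ in $C^0$ and $O(Y^{-1})$ in $C^2$. Interpolation gives the $C^1$ bound.
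\end{proof}

\begin{lem}[A local kick]\label{lkick}
Suppose that the period starting at a point $y$ of large level $Y$ has a collision inside an interval $I$ with $|I|\le Y^{-2}$. Add $\zeta^1+\zeta^2(t-t_I)$ to $\ell$ near this collision, leaving the rest of the trajectory unobstructed, and let $F_\zeta$ be the new map. For small $\zeta$,
\[
F_\zeta(y)=F(y+\Xi^+(\zeta)),\qquad F_\zeta^{-1}(Fy)=y+\Xi^-(\zeta),
\]
where $\Xi^\pm(0)=0$, $d\Xi^\pm=\mp E_I+O(1/Y)$ and $d^2\Xi^\pm=O(1)$. The matrix $E_I$ depends only on $I$ and $\ell$, and $\|E_I^{\pm1}\|\le C$.
\end{lem}
\begin{proof}
Let $\lambda^1+\lambda^2(t-t_I)$ be the tangent line of the wall at the collision. An incoming line $z+v(t-t_I)$ continues as the line with parameters $(z,v)-2\lambda$. The collision time has derivative $O(1/Y)$ in $\zeta$, so $d\lambda/d\zeta=\mathrm{Id}+O(1/Y)$, and the second derivatives are bounded. If the incoming line is fixed, the outgoing one changes by $-2\,d\lambda$. If the outgoing line is fixed, the incoming one changes by $2\,d\lambda$. Now transport these changes to the beginning of the period by Lemma~\ref{lnf}(a).
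\end{proof}

\section{Loss of memory}\label{s3}
In this section the orbits stay at high energy. We show that the increments of the level have a very small mean and a definite variance, regardless of the initial unstable curve.

\subsection{Standard families}
Fix $\Delta_0\notin[0,4]$ and let $A=A_{\Delta_0}$. Let $\Lambda$ be its expanding eigenvalue. The unstable slope is $\fa=\Lambda-1$.

Given a word $\bi\in\Z^K$, apply successively the affine maps $(x,p)\mapsto(0,i_k)+A(x,p-i_k)$, and let $x_0=x,x_1,\dots,x_K$ be the first coordinates. The \emph{cell} of $\bi$ is the closed polygon on which $|x_k|\le\frac12$ for all $k$. Let $\cC_K$ be the largest number of cells with a common point.

\begin{mydef}\label{dreg}
The value $\Delta_0$, or a wall with this value, is \emph{regular at infinity} if $\cC_K=o(|\Lambda|^K)$.
\end{mydef}

Up to a bounded factor, $\cC_K$ is the virtual complexity of \cite[Section 6.1]{DD2}. Since $\cC_K\le2^K$, the condition holds if $\Delta_0<-\frac12$ or $\Delta_0>\frac92$. It also holds if $\Delta_0$ is transcendental (Appendix~\ref{app}). We assume it from now on.

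A \emph{scheme} is a sequence of maps $H_i$ of $\R^2$ with $\|H_i-A\|_{C^2}\le\eps_0$ which defines a map $F$ of the strip as in Lemma~\ref{lnf}(b). The successive indices $L_1,L_2,\dots$ form the \emph{itinerary}. A scheme need only be defined for the indices that our orbits can reach, and only its values on $[-2,2]^2$ matter. So if $\Delta$ is close to $\Delta_0$, then both $(G_i)$, for large $i$, and the constant sequence $A_\Delta$ are schemes.

A \emph{pair} $(\gamma,\rho)$ consists of a curve $p=\gamma(x)$, $x\in\R$, and a signed density $\rho(x)$ of bounded variation vanishing outside $[-\frac12,\frac12]$. We require $\|\gamma-\fa x-c\|_{C^2}\le\eta$ for some $c$, the \emph{height} of the pair. A \emph{family} $\nu$ is a sum, or an integral, of pairs. It defines a signed measure on the strip. Put
\[
|\nu|=\sum\|\rho\|_{L^1},\qquad V(\nu)=\sum\var\rho ,
\]
the variation being taken over $\R$. Then $|\nu|\le V(\nu)$. Two families are \emph{$d$-matched} if they have the same densities, on curves at $C^1$ distance at most $d$.

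\begin{lem}[Growth and matching]\label{lgrow}
One can choose $K$, $\eta$ and $\eps_0$ so that every scheme maps families to families, and the following holds.
\begin{enumerate}
\item[(a)] $V(F_*\nu)\le CV(\nu)$ and $V(F^K_*\nu)\le\frac12V(\nu)+C|\nu|$.
\item[(b)] Let $\nu,\tilde\nu$ be $d$-matched and $\sup_i\|H_i-\tilde H_i\|_{C^1}\le\eps$. Then $\tilde F^K_*\tilde\nu=\nu'+e$. Here $\nu'$ is $(\frac d2+C\eps)$-matched with $F^K_*\nu$, matched pairs come from the same word, and $e$ has total mass zero with
\[
|e|\le C(d+\eps)V(\nu),\qquad V(e)\le CV(\nu).
\]
\end{enumerate}
\end{lem}
\begin{proof}
In the coordinates $x$ and $w=q-\fa x$ the map $A$ is $(x,w)\mapsto(\Lambda x+w,\,w/\Lambda)$. Hence, if $\eps_0\ll\eta\ll1$, each branch maps our class of curves to itself. It contracts $C^1$ distances between curves by the factor $|\Lambda|^{-1/2}$, up to an error $C\eps$ when the two schemes differ. Choose first $K$ so that $|\Lambda|^{-K/2}\le\frac12$ and $2|\Lambda|^{-K}(1+2\cC_K)\le\frac12$.

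A word $\bi$ maps $\gamma$ to a curve $\gamma_\bi$. It induces a diffeomorphism $T_\bi$ of the $x$ axis with $|T_\bi'|\ge|\Lambda|^K/2$ and $|T_\bi''|\le C$, if $\eta$ is small. The points of $\gamma$ with itinerary $\bi$ lie over an interval $U_\bi$, and the image density is $\rho_\bi=(\rho1_{U_\bi}/|T_\bi'|)\circ T_\bi^{-1}$. Therefore
\[
\var\rho_\bi\le2|\Lambda|^{-K}\Big(\var_{U_\bi}\rho+\sum_{\partial U_\bi}|\rho|\Big)+C\int_{U_\bi}|\rho| .
\]
As $\eps_0\to0$, the points with itinerary $\bi$ approach the cell of $\bi$, and there are none if this cell is empty. By compactness there is $r_0>0$ such that, for small $\eps_0$, an interval of length $r_0$ meets at most $\cC_K$ of the closed intervals $\overline{U_\bi}$. On such an interval $\sup|\rho|\le\var\rho+r_0^{-1}\int|\rho|$. Summing gives the second bound in (a). The first is obtained in the same way.

In (b), the maps $T_\bi$ and $\tilde T_\bi$ are $C(d+\eps)$-close in $C^1$. Their inverses and the endpoints of $U_\bi$ and $\tilde U_\bi$ are also $C(d+\eps)$-close. So $\|\tilde\rho_\bi-\rho_\bi\|_{L^1}\le C(d+\eps)\var\rho$. Only boundedly many words occur for each pair. Take $\nu'=\sum(\tilde\gamma_\bi,\rho_\bi)$ and $e=\sum(\tilde\gamma_\bi,\tilde\rho_\bi-\rho_\bi)$.
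\end{proof}

Iterating (b), we see that the laws of the first $h$ symbols under $\nu$ and $\tilde\nu$ differ in total variation by at most
\begin{equation}\label{tv}
C(d+h\eps)V(\nu).
\end{equation}
The same bound holds for the integrals of a fixed Lipschitz function at any time $nK\le h$. Translating a pair vertically by an integer $r$ amounts to replacing $H_i$ with $H_{i+r}$, so \eqref{tv} applies to translations too.

\subsection{Decay of correlations}
We use Chernov's theorem \cite{C}, in the form of \cite[Proposition 4.1]{DD1}. It states that a piecewise linear hyperbolic automorphism of a $2$-torus is mixing under three conditions: its discontinuity lines are transversal to the invariant directions; their images at different times meet in finitely many points; and the number of images up to time $n$ through a point is $O(n)$. These conditions are checked for \eqref{saw} in \cite[Section 4]{DD1}. They pass to finite covers, so \eqref{saw} is mixing on $\R^2/\Z^2$ and on $\R^2/(\Z\times2\Z)$.

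\begin{lem}\label{lmem}
If $\eps_0$ is small enough, there is $\vartheta<1$ with the following property. Suppose that $\|H_{i+1}-H_i\|_{C^1}\le\eps$, and let $n\le h$. Let $\nu$ have total mass zero and heights $Y+O(h)$, for some integer $Y$. If $|\psi|\le1$ and $\psi$ depends only on the increments $L_{s+1}-L_s$ with $nK<s\le(n+h)K$, then
\[
|\nu(\psi)|\le C(\vartheta^n+h^2\eps)V(\nu).
\]
\end{lem}
\begin{proof}
Denote by $\|\nu\|_n$ the supremum of $|\nu(\psi)|$, and put $\eps_*=h^2\eps$. By \eqref{tv}, translating the pairs by integers $O(h)$ changes $\|\nu\|_n$ by at most $C\eps_*V(\nu)$. We may thus start from heights in $[Y,Y+1)$. All the families below then have heights within a fixed multiple of $h$ from $Y$. For such families we prove by induction that $\|\nu\|_n\le M(\vartheta^n+\eps_*)V(\nu)$, with $\vartheta\in[0.9,1)$ and $M$ to be chosen. Assume this bound for all $k<n$. The constants $C$ below do not depend on $M$ or $\vartheta$.

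\emph{Small families.} Let $e$ have mass zero, $V(e)\le C$ and $|e|\le d\le1$. Put $r=\lceil\log_2(1/d)\rceil$. Lemma~\ref{lgrow}(a) gives $V(F^{rK}_*e)\le Cd$. We use the inductive hypothesis if $r\le k$, and the bound $\|e\|_k\le d$ otherwise. In both cases
\begin{equation}\label{small}
\|e\|_k\le CM\sqrt d\,(\vartheta^k+\eps_*),\qquad k<n.
\end{equation}

\emph{Matched families.} Let $\nu_1,\nu_2$ be $d$-matched with $V(\nu_1)\le C$. By Lemma~\ref{lgrow}(b), the $r$-th block of $K$ steps produces an error $e_r$ with $|e_r|\le Cd2^{-r}$ and $V(e_r)\le C$. The matched parts have the same itineraries and cancel. Apply \eqref{small} to $e_r$ for $r\le k$, and the bound $|e_r|$ for $r>k$. Since $\vartheta>2^{-1/2}$, the sum converges, and $\nu_1-\nu_2$ also satisfies \eqref{small}.

\emph{Mixing.} Let $V(\nu)\le1$. We claim that for each $d>0$ there is $n_0$ such that, for small $\eps_0$, the family $F_*^{n_0K}\nu$ is after integer translations $Cd$-matched with a family $e$ of mass zero satisfying $|e|\le Cd$ and $V(e)\le C$.

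Let $\phi$ be Lipschitz on the closed strip and $1$-periodic in $p$. For the scheme $A$ we have $\nu(\phi\circ F^{n_0K})\to0$ as $n_0\to\infty$, uniformly in $\nu$. Indeed, by \eqref{tv}, averaging $\nu$ over vertical translations of size at most $d'$ changes this integral by $O(d')$. The averaged measures project to a precompact set of densities in $L^1$ of the torus, and on such a set mixing is uniform. By \eqref{tv} the integral changes by $O(n_0\eps_0)$ when $A$ is replaced by our scheme.

After $n_0$ blocks all the curves are within $C(2^{-n_0}+\eps_0)$ of lines $p=\fa x+c$. Take $1/d\in\mathbb N$, and let $\phi_k$ and $u_l$ be the piecewise linear partitions of unity of mesh $d$ on $\R/\Z$ and on $[-\frac12,\frac12]$. Split each pair with the weights $\phi_k(c)$, and move the $k$-th part to the line $p=\fa x+Y+kd$. Let $\rho_k$ be the total density on this line, and let $e$ be the resulting family. Then
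\[
\|\rho_k\|_{L^1}\le\sum_l\Big|\int\rho_ku_l\Big|+Cd\var\rho_k .
\]
The finitely many integrals on the right are as small as we wish, by the previous paragraph with $\phi=\phi_k(p-\fa x)u_l(x)$. This proves the claim.

For $n>n_0$ we conclude that $\|\nu\|_n\le CM\sqrt d\,(\vartheta^{n-n_0}+\eps_*)+C\eps_*$. Choose $d$ so that $C\sqrt d\le\frac14$, then $\vartheta$ so that $\vartheta^{-n_0}\le2$, and then $M$ large. This closes the induction. The case $n\le n_0$ is trivial.
\end{proof}

Consider the scheme $A_\Delta$, with $\Delta$ near $\Delta_0$. Lebesgue measure on the \emph{band} $\{r\le p-\fa x<r+1\}$ is a family, and it projects to Lebesgue measure on the torus. The increments
\[
L_{s+1}-L_s=(2-\Delta)x_s-x_{s-1}-x_{s+1},\qquad s\ge1,
\]
are stationary with mean zero. By Lemma~\ref{lmem} their covariances decay exponentially, uniformly in $\Delta$. So $\sigma=\sigma(\Delta)$ exists and is continuous, and
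\begin{equation}\label{gk}
E(L_{s'}-L_s)^2=\sigma^2(s'-s)+O(1).
\end{equation}
If $\sigma$ were zero, the sums $x_1+\dots+x_n$ would be bounded in $L^2$. The increment of $p$ would then be the coboundary of a function $\chi\in L^2(\R^2/\Z^2)$. The function $e^{\pi i(p-\chi)}$ would be invariant and nonconstant on $\R^2/(\Z\times2\Z)$, which is impossible. Thus $\sigma>0$.

\subsection{Drift and variance}
We return to the map $F$ of a wall with $\Delta$ near $\Delta_0$.

\begin{prp}\label{pmom}
Let $Y$ be large, and let $\nu$ be a nonnegative family of mass one with heights $Y+O(1)$ and $V(\nu)\le\exp(\log^{5/2}Y)$. If $\frac1{30}\log^3Y\le s\le s'\le Y^{1/40}$, then
\[
|E_\nu(L_{s+1}-L_s)|\le Y^{-7/5},\qquad E_\nu(L_{s'}-L_s)^2=\sigma^2(s'-s)+O(1).
\]
Here $\sigma=\sigma(\Delta')$ for any $\Delta'$ with $|\Delta'-\Delta|\le1/Y$.
\end{prp}
\begin{proof}
Let $h=Y^{1/40}$, and let $\nu_r$ be Lebesgue measure on the $r$-th band. After $s/2$ steps the image of $\nu$ has $V\le C$. Apply Lemma~\ref{lmem} with $\eps=CY^{-3/2}$. The laws of the increments in question under $\nu$ and $\nu_Y$ differ by $O(h^2Y^{-3/2})$. It thus suffices to treat $\nu_Y$. The second estimate follows from \eqref{gk} and \eqref{tv}, comparing $(G_i)$ with $A_{\Delta'}$.

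For the first, note that $\{L\le Y\}$ has finite measure and $F$ preserves $\mu$. Hence
\[
\sum_r\big[\nu_r(L_{s+1}>Y)-\nu_r(L_s>Y)\big]=0 .
\]
Only $r=Y+O(h)$ contribute. By \eqref{tv}, $\nu_r(L_s>Y)=\nu_Y(L_s>2Y-r)+O(h^2Y^{-3/2})$, and likewise for $s+1$. Summing over $r$ gives $E_{\nu_Y}(L_{s+1}-L_s)=O(h^3Y^{-3/2})=o(Y^{-7/5})$.
\end{proof}

\begin{lem}[Slow motion]\label{lslow}
For large $Y$,
\[
\mu\Big(L_0=Y,\ \max_{0\le t\le Y^{1.95}}|L_t-Y|\ge Y/4\Big)\le Y^{-100}.
\]
\end{lem}
\begin{proof}
Cover $\{L=Y\}$ by boundedly many bands. Condition on the initial line and on the itinerary up to time $t$. The conditional law is a pair. Stop when $|L_t-Y|\ge Y/4$, or when this normalized pair has $V>\exp(\log^2Y)$. By Lemma~\ref{lgrow}(a), the second event has measure at most $CY^2\exp(-\log^2Y)$.

Let $k=\lceil\log^3Y\rceil$. Subtract from each increment its conditional mean given the information available $k$ steps earlier. By Proposition~\ref{pmom} these means add up to $O(Y^{0.55})$. What remains splits, according to $t$ modulo $k+1$, into $k+1$ martingales with bounded increments. Azuma's inequality completes the proof.
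\end{proof}

\section{Fresh collisions}\label{s4}
We now let the orbit pass through low energies. Our aim is to show that, whenever it is back at a high level, its law given the past levels is again a standard family.

\subsection{The setting}\label{s41}
If $\ell_*'$ has a jump, $\Delta(\ell_\omega)$ is strictly monotone in each $\omega_I^1$. It is therefore almost surely transcendental. By a countable covering, it suffices to prove the Main Theorem for those $\omega$ for which $\ell_\omega$ has a given positive lower bound and $\Delta(\ell_\omega)$ lies in a small neighborhood of a given regular value $\Delta_0$.

Let $N$ be a large power of $2$. We use the parameters
\begin{gather*}
\alpha=10^{-3},\qquad N'=N^{1-4\alpha},\qquad Q=\lfloor N^{1.6}\rfloor,\qquad m=\lfloor N^{1/50}\rfloor,\\
u=\lceil\log^3N\rceil,\qquad \delta=N^{-400}=2^{-j},\qquad c_N=2^{-j^2}.
\end{gather*}
Fix a small dyadic number $t_*>0$. The dyadic intervals $I\subset[t_*,2t_*]$ of length $\delta$ are called \emph{active}. For them put $\zeta_I=c_N\omega_I$. \emph{All other coefficients are frozen}, and the estimates are uniform in their values. Let $\ell^*$ be the wall with all $\zeta_I=0$, and $\sigma_N=\sigma(\Delta(\ell^*))$. The $\zeta_I$ change $\Delta$ by $O(c_N)$, so Proposition~\ref{pmom} holds with $\sigma_N$ for all these walls, at all the levels considered below.

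We follow the periods $-2Q\le s\le2N^2$, which form the \emph{window}. Let $\bP$ be the product of the law of $(\zeta_I)$ and of $\mu$, restricted to the orbits with $|v|\le N^3$ at time $-2Q$. Its mass is $O(N^3)$, and all levels in the window are $O(N^3)$. Since every wall preserves $\mu$, we may take $y_s$ as the independent variable for any $s$.

The period $s$ \emph{touches} an active interval $I$ if the particle comes within $\delta^3$ of the wall $\ell^*$ at some time in $s+I$. As $c_N\ll\delta^3$, a piece of trajectory which does not touch $I$ does not depend on $\zeta_I$. A touch forces the particle to be within $C(1+|v|)\delta$ of the wall at time $s+t_I$. Therefore
\begin{equation}\label{touch}
\mu\big(\text{the period $s$ touches $I$ and $|v_s|\le R$}\big)\le CR^2\delta,\qquad R\ge1 .
\end{equation}
A period with $L_s>0$ touches at most $CL_s$ active intervals. Let $\tau$ be the first time by which the periods of the window with $L_s=0$ have made more than $N^{5/2}$ touches in total. By \eqref{touch},
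\begin{equation}\label{tau}
\bP(\tau\le N^2)\le CN^{-1/2}.
\end{equation}

Fix a bounded rectangle $\Pi$ in the phase space. For $t\ge0$ the \emph{data at time $t$} are the levels $L_0,\dots,L_t$, the indicator of $y_0\in\Pi$, and $\min(\tau,t+1)$. They generate a filtration $\cG_t$.

For Theorem~\ref{tdisp} we use the same notation with a fixed wall. There are then no active intervals, and $\tau=\infty$.

\begin{prp}\label{pcond}
Let $0\le t\le N^2$. Restrict $\bP$ to $\{L_t\ge N'/2,\ \tau>t\}$. Up to an error $N^{-10}$ in total variation, the joint law of the data at time $t$ and of $L_{t+1},\dots,L_{t+2m}$ is a mixture of laws of the following kind. The data are fixed, and the later levels are generated, for one of our walls, by a nonnegative pair of mass one with $V\le\exp(C\log^2N)$.
\end{prp}

\subsection{Repeated touches}
A \emph{stretch} is a maximal interval of periods of the window on which $L_s\ge\sqrt N/2$. A period is \emph{deep} if $L_s\ge\sqrt N$, and \emph{shallow} otherwise. By \eqref{level}, at most $CN^{3/2}$ stretches contain a deep period.

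\begin{lem}\label{lrec}
If $t_*$ is small, the following holds in the window, outside a set of $\bP$-measure $N^{-20}$.
\begin{enumerate}
\item[(a)] If $s$ belongs to a stretch, then $y_s$ is at distance at least $\delta^{1/4}$ from the boundary of the strip, and the collision times of the period $s$ are at distance at least $3\delta^2$ from $\delta\Z$. No period touches more than $\delta^{-1/4}$ active intervals.
\item[(b)] If $L_t\ge N'/2$, then $L_s\ge N'/4$ for $|s-t|\le Q$.
\item[(c)] Two periods of the same stretch never touch the same active interval.
\item[(d)] Let $a<b$ be periods in different stretches. Suppose that both touch an active interval $I$, and that no period between them does. Let $a'<b$ be any period not earlier than the beginning of the stretch of $a$, and let $b'\ge b+u$ lie in the stretch of $b$. Then $a'$ and $b'$ touch no common active interval.
\end{enumerate}
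\end{lem}
\begin{proof}
Part (a) follows from invariance of $\mu$ and \eqref{touch}. Its failure has measure $O(N^8\delta^{1/4})$. Part (b) follows from Lemma~\ref{lslow}. We assume (a) from now on. Then, within a stretch, touching $I$ means colliding at a time where $\chi_I=1$.

Along a stretch $dF=A_\Delta+O(N^{-1/2})$. So there are invariant cones, and $\|dF^{n+n'}\|$ is comparable with $\|dF^n\|\,\|dF^{n'}\|$. The chain rule then gives $\|d^2F^n\|\le C\|dF^n\|^2$. If $\lambda\ge\|dF^n(y)\|$, it follows from (a) that the points within $C\delta^{1/2}/\lambda$ of $y$ have the same itinerary for $n$ steps, with comparable derivatives. The same is true backwards in time.

We use the following principle. Let $E$ be a subset of a square. Suppose that each point of $E$ is the center of a disc of radius $\delta^{1/2}/\lambda$, smaller than the side of the square, where $\lambda\ge1$ may depend on the point. Suppose that on this disc there is a function $\Psi$ with
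\begin{equation}\label{princ}
|\nabla\Psi|\ge\frac\lambda{CN^3}\ \text{ at the center},\qquad\|d^2\Psi\|\le C\lambda^2,\qquad|\Psi|\le C\delta\ \text{ on }E .
\end{equation}
Then $\nabla\Psi$ is nearly constant on the disc, and $E$ fills at most a fraction $CN^3\delta^{1/2}$ of it. By Vitali's covering lemma the same is true of the square.

\emph{Proof of} (c). Fix the wall, the periods $a<b$, and the ordinal numbers of the two collisions within them. Let $\Psi$ be the difference of their times $\theta$, as a function of $y_a$, and let $\lambda=\|dF^{b-a}\|$. By Lemma~\ref{lnf}(a), the differential of a collision time is $-(dx+\theta\,dp)/p+O(p^{-2})$. The kernel of this form is close to the vertical, because $t_*$ is small. The $x$ component of $A^n(0,1)$ is $(\Lambda^n-\Lambda^{-n})/(\Lambda-\Lambda^{-1})$, which is comparable with $\|A^n\|$ for all $n\ge1$. By continuity for bounded $n$, and by the cones for large $n$, the same holds for $dF^n$, for nearly vertical vectors, and for the form $dx+\theta\,dp$. Evaluate $d\Psi$ on the kernel of the differential of the first collision time. This gives \eqref{princ}. Summing over unit squares, periods and ordinals, we find that (c) fails on a set of measure $O(N^{16}\delta^{1/2})$.

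\emph{Proof of} (d). We may assume (c). Fix $a,b,a',b'$, the interval $I$, the point $y_b$, and all the coefficients except $\zeta=\zeta_I$. The trajectory between the two touches of $I$ does not depend on $\zeta$. By (c), the other periods of the two stretches do not touch $I$. They are thus governed by the map with $\zeta=0$, which we denote by $F$. By Lemma~\ref{lkick}, $\zeta$ enters only through the two initial points
\[
y^+=y_b+\Xi^+(\zeta),\qquad y^-=F^{-1}y_{a+1}+\Xi^-(\zeta).
\]
The orbit of $y^+$ gives the rest of the stretch of $b$. The backward orbit of $y^-$ gives the earlier part of the stretch of $a$. Both $\Xi^+$ and $\Xi^-$ have differential $\pm E_I+o(1)$, with the same matrix $E_I$.

Fix the ordinal of a collision in the period $b'$, and let $\Psi^+(\zeta)$ be its time. If $a'\le a$, define $\Psi^-(\zeta)$ in the same way from a collision in the period $a'$. If $a<a'<b$, let $\Psi^-$ be the constant time $\theta(t_{I'})$, where $I'$ is one of the at most $\delta^{-1/4}$ intervals touched by $a'$. Put $\lambda^+=\|dF^{b'-b}(y^+)\|$. Put $\lambda^-=\|dF^{a'-a}(y^-)\|$ if $a'<a$, and $\lambda^-=1$ otherwise. We check \eqref{princ} for $\Psi=\Psi^+-\Psi^-$ and $\lambda=\max(\lambda^+,\lambda^-)$. Since $b'-b\ge u$, the radius $\delta^{1/2}/\lambda$ is much smaller than $c_N$. Only the lower bound on the gradient needs proof.

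We have $|\nabla\Psi^+|\ge\lambda^+/(CN^3)$, and $d\Psi^+\circ E_I^{-1}$ is nearly proportional to the form annihilating the stable direction of $A_\Delta$. Also $|\nabla\Psi^-|\le C\lambda^-$. If $\lambda^-\le\lambda^+/N^4$, the first gradient dominates. Otherwise $a-a'$ is large. Then $|\nabla\Psi^-|\ge\lambda^-/(CN^3)$, and $d\Psi^-\circ E_I^{-1}$ is nearly proportional to the form annihilating the \emph{unstable} direction. The two gradients are uniformly transversal and cannot cancel. This proves \eqref{princ}.

So the conditional probability of a common touch is $O(N^3\delta^{1/2})$. Integrate in $y_b$ and sum over $I$ using \eqref{touch}. Then sum over the four periods, the ordinals and $I'$. The total is $O(N^{25}\delta^{1/4})$.
\end{proof}

\subsection{Proof of Proposition~\ref{pcond} for random walls}
Call $(s,I)$ \emph{fresh} if the following conditions hold:
\begin{itemize}
\item $t-Q\le s<t$, $L_s\ge N'/4$, and $y_s$ is at distance at least $\delta^{1/4}$ from the boundary of the strip;
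\item no earlier period of the window touches the active interval $I$;
\item the straight line followed by the particle at time $s+t_I$ meets $\ell^*$ at a time in $s+I$, at distance at least $2\delta^2$ from the endpoints.
\end{itemize}

\emph{A fresh pair exists.} Assume that $L_t\ge N'/2$, that $\tau>t$, and that the conclusions of Lemma~\ref{lrec} hold. By (b), the $Q$ periods preceding $t$ lie in one stretch, and each of them collides in at least $N'/C$ active intervals. By (c), all these intervals are distinct. The shallow periods before $t$ have made at most $CN^{5/2}$ touches. So all but $CN^{5/2}/N'$ of our $Q$ periods $b$ collide in an interval $I(b)$ that no earlier shallow period has touched.

Suppose that none of the pairs $(b,I(b))$ is fresh. Let $a(b)$ be the last period before $b$ that touches $I(b)$. It is deep, and by (c) it lies in an earlier stretch. If $b'\ge b+u$, then by (d) the period $a(b')$ precedes the whole stretch of $a(b)$. Since at most $CN^{3/2}$ stretches contain deep periods, there are at most $CuN^{3/2}$ such $b$. Thus $Q\le CN^{5/2}/N'+CuN^{3/2}$, which is false.

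\emph{The conditional law.} Fix $(s,I)$, the point $y_{-2Q}$, and all coefficients except $\zeta_I$. The event that $(s,I)$ is the first fresh pair does not depend on $\zeta_I$. On this event, neither does the trajectory before time $s+t_I$. Let $F'$ be the map with $\zeta_I=0$. By Lemma~\ref{lkick}, $y_{s+1}=F'\tilde y$, where $\tilde y=y_s+\Xi^+(\zeta_I)$. The density of $\tilde y$ has total variation at most $C/c_N$. Slicing it along lines of slope $\fa$ gives a nonnegative family with $V\le C/c_N$.

Replace the orbit after time $s$ by the $F'$-orbit of $\tilde y$, and retain the itineraries which stay above $N'/4$ up to time $t$ and have $L_t\ge N'/2$. The two orbits agree until $I$ is touched again. If this happens by time $t+2m$ along a retained itinerary, it violates (c). So the replacement and the restriction change the law by $O(N^{-20})$.

By Lemma~\ref{lgrow}(a), the retained part of the family still has $V\le C/c_N$ at time $t$. The data are constant on each of its pairs. Indeed, a pair has a single itinerary from $s$ to $t$, and all the times with bounded speed precede $s$. The pairs whose variation exceeds $N^{20}/c_N$ times their mass carry a fraction $O(N^{-20})$ of the total mass. Since $1/c_N=\exp(C\log^2N)$, the proposition follows.\qed

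\subsection{Proof of Proposition~\ref{pcond} for dispersing walls}
Here the past is controlled by cones. In the coordinates $(z,v)$, a free flight of duration $t$ and a collision with relative speed $w$ have differentials
\[
\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\2\ell''/w&1\end{pmatrix}.
\]
So the positive quadrant is invariant, and the norm $|dz|+|dv|$ does not decrease on it. If a period contains a collision, the sum of $2\ell''/w$ over its collisions is at least some $c>0$. Its differential is then entrywise at least $\left(\begin{smallmatrix}1&1\\c&1\end{smallmatrix}\right)$. By convexity, the particle crosses $z=0$ between two collisions of the same period. Hence the number of collisions per period is bounded at bounded speed.

Call an orbit \emph{good} if, throughout the window, it stays at distance at least $N^{-30}$ from the grazing states $\pm(\ell,\ell')$, and at integer times also from the wall, from $\{|v|=v_*\}$ and from $\partial\Pi$. An orbit that comes $\eps$-close to grazing stays $C\eps$-close for a time $\eps$. By invariance of area, the orbits that are not good have measure $O(N^{-25})$.

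Foliate the phase space at time $-2Q$ by horizontal segments parametrized by $z$, and push them forward to time $t$. The distances just listed are Lipschitz along the image curves, because the norm of tangent vectors does not decrease in time. So a good orbit lies on an arc of length $N^{-30}/C$ on either side of it, along which these distances stay above $N^{-30}/2$. The data are constant on this arc. The implicit function theorem for the collision times gives $\|d^2F\|\le N^C$ along its past.

Let $e_i$ and $f_i$ be the first and second derivatives of the parametrized curve at time $i$. Then $f_t=\sum_idF^{t-i-1}d^2F(e_i,e_i)$, where only periods with a collision contribute. After such a period both components of $e_{i+1}$ are at least $|e_i|/C$. As the matrices are nonnegative, $\|dF^{t-i-1}\|\le C|e_t|/|e_i|$. Therefore
\[
\frac{|f_t|}{|e_t|^2}\le C\sum_{i<t}\|d^2F(y_i)\|\,\frac{|e_i|}{|e_t|}.
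\]
The last $N'/C$ periods have level at least $N'/4$. Each of them expands by a definite factor and has $\|d^2F\|\le C/N'$. So the sum is $O(1/N')$. This bounds the curvature of the arc and the logarithmic derivative of the density on it. The same periods bring its slope within $o(1)$ of $\fa$.

Cut the image curves by the grid $x\in N^{-31}\Z$. Each piece containing a good orbit is a pair with constant data, and its variation is at most $CN^{31}$ times its mass. The other pieces have total measure $O(N^{-25})$.\qed

\section{Brownian approximation}\label{s5}
We keep the setting of Section~\ref{s41}. The next proposition describes the level during a whole window, using a clock which stops at low energies.

\begin{prp}\label{pbm}
On an extension of our measure space there are a standard Brownian motion $\beta$, independent of $\cG_0$, and a set of times $\mathcal T$ containing every $t<N^2$ with $L_t\ge N^{1-3\alpha}$, with the following property. Put $\kappa_t=\#(\mathcal T\cap[0,t))$ and
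\[
\mathcal X(s)=L_0+\sigma_N\beta_s+\max_{r\le s}\,(L_0+\sigma_N\beta_r)^- .
\]
Then, outside a set of measure $CN^{-1/2}$,
\[
|L_t-\mathcal X(\kappa_t)|\le N^{1-3\alpha}\quad\text{for all }0\le t\le N^2 .
\]
\end{prp}
\begin{proof}
Let $h_i=\bE(L_{im+u}\mid\cG_{im})$ and $\xi_i=h_{i+1}-h_i$. Then $|h_i-L_{im}|\le Cu$ and $|\xi_i|\le Cm$. Call the block $[im,(i+1)m)$ \emph{high} if $h_i\ge N'$, and \emph{low} otherwise. Let $\mathcal T$ be the union of the high blocks.

By Proposition~\ref{pcond} and Markov's inequality, the conditional error in total variation is at most $CN^{-5}$ outside a $\cG_{im}$-measurable set of measure $N^{-5}$. Off this set, on a high block with $\tau>im$, Proposition~\ref{pmom} gives
\begin{equation}\label{block}
|\bE(\xi_i\mid\cG_{im})|\le mN^{-1.3},\qquad\operatorname{Var}(\xi_i\mid\cG_{im})=\sigma_N^2m+O(u\sqrt m).
\end{equation}
Stop at the first high block for which \eqref{block} fails. By \eqref{tau}, this happens before time $N^2$ on a set of measure at most $CN^{-1/2}$. Let $M_i$ be the martingale obtained by summing the centered $\xi_k$ over the high blocks $k<i$ before the stop.

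We apply Skorokhod's embedding \cite[Theorem A.1]{HH}, conditionally on $\cG_0$. It gives $M_i=\sigma_N\beta_{T_i}$. The conditional mean of $\sigma_N^2(T_{i+1}-T_i)$ is the conditional variance of $M_{i+1}-M_i$, and its $k$-th moment is at most $C_km^{2k}$. By Burkholder's inequality and \eqref{block}, before the stop
\[
|T_i-\kappa_{im}|\le N^{1.1}+CN^2u/\sqrt m
\]
outside a set of measure $O(N^{-1})$. The modulus of continuity of $\beta$ then gives
\begin{equation}\label{embed}
|M_i-\sigma_N\beta_{\kappa_{im}}|\le N'
\end{equation}
outside another such set.

Write $h_i=Z_i+R_i$, where $R_i$ is the sum of the $\xi_k$ over the low blocks $k<i$. By \eqref{block}, $Z_i=h_0+M_i+O(N^{0.7})$. A completed run of low blocks begins with $h<N'$ and ends with $h\ge N'$, so it increases $R$. Within a run, $R$ varies by $O(N')$. Hence for $k\le i$ we have $R_i\ge R_k-CN'\ge-Z_k-CN'$, and also $R_i\ge-CN'$. On the other hand, if $k$ is the end of the last low block before $i$, then $R_i=h_k-Z_k\le CN'-Z_k$; if there is no such block, $R_i=0$. Thus
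\[
R_i=\max_{k\le i}Z_k^-+O(N').
\]
Together with \eqref{embed}, this gives $L_t=\mathcal X(\kappa_t)+O(N')$, and $N'=o(N^{1-3\alpha})$.
\end{proof}

\section{Proof of the Main Theorem}\label{s6}
We prove the Main Theorem and Theorem~\ref{tdisp} together. For the latter, the steps which average over $\omega$ are omitted. We write $S_nf=\sum_{t<n}f\circ F^t$.

\subsection{The set $B$}
We must show that the clock of Proposition~\ref{pbm} loses little time, except on a set of finite measure. For this we compare the times spent at neighboring scales.

Fix a smooth $\psi\ge0$, supported in $[\frac12,4]$ and positive on $[1,2]$, with $\int\psi=1$. Put $Y=N^{1-\alpha}$ and $\psi_N=Y^{-1}\psi(L/Y)$. Let $\mathcal E_N$ be the set of points for which the inequality
\begin{equation}\label{win}
|S_{N^2}(\psi_N-\psi_{2N})|\le N^{1-\alpha/3}\,1_{\{L\le N^{1+\alpha/6}\}}
\end{equation}
fails.

\begin{lem}\label{lwin}
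For almost every $\omega$, $\mu(\mathcal E_N)\le N^{-1/3}$ for all large dyadic $N$.
\end{lem}
\begin{proof}
The left side of \eqref{win} vanishes if $L_0>CN^2$, so we may use $\bP$. If $L_0>N^{1+\alpha/6}$, then $\mathcal X$ stays above $9Y$ up to time $N^2$, except with probability $N^{-10}$. In this case the left side vanishes by Proposition~\ref{pbm}.

Otherwise let $\phi''=\psi_N-\psi_{2N}$, regarded as a function of the level, with $\phi=0$ near $0$. Then $\phi'$ is supported in $[Y/2,8Y]$, $|\phi'|\le1$ and $|\phi|\le CY$. By Proposition~\ref{pbm}, the sum in \eqref{win} differs from $\int_0^\kappa\phi''(\mathcal X)\,ds$, with $\kappa=\kappa_{N^2}$, by $O(N^2\cdot Y^{-2}\cdot N^{1-3\alpha})=O(N^{1-\alpha})$. By It\^o's formula,
\[
\frac{\sigma_N^2}2\int_0^\kappa\phi''(\mathcal X)\,ds=O(Y)-\sigma_N\int_0^\kappa\phi'(\mathcal X)\,d\beta .
\]
We use the Gaussian tails of Brownian local time and the exponential martingale inequality. Except with probability $N^{-10}$, the process $\mathcal X$ spends at most $YN\log^2N$ units of time in $[0,8Y]$ before $N^2$, and the stochastic integral stays below $\sqrt{YN}\log^3N=o(N^{1-\alpha/3})$.

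So the mean of $\mu(\mathcal E_N)$ over the active coefficients is $O(N^{-1/2})$. Markov's inequality and the Borel--Cantelli lemma complete the proof.
\end{proof}

Fix such an $\omega$. Divide $[0,n)$ into consecutive intervals of length $N^2$, leaving an incomplete interval at each end. Apply \eqref{win} to the complete intervals which start outside $\mathcal E_N$, and the trivial bound $CN^{1+\alpha}$ to the others. Averaging over the $N^2$ possible offsets, we get
\[
|S_n(\psi_N-\psi_{2N})|\le S_nR_N+CN^{1+\alpha},
\]
where
\[
R_N=N^{-1-\alpha/3}\,1_{\{L\le N^{1+\alpha/6}\}}+CN^{\alpha-1}1_{\mathcal E_N}.
\]
Since $\int R_N\,d\mu\le CN^{-\alpha/6}$, the sum $\bar R_N=R_N+R_{2N}+R_{4N}+\cdots$ is integrable. Add these inequalities over the dyadic scales from $N$ to about $\sqrt n$. At the last scale use $S_n\psi_{N}\le CnN^{\alpha-1}$. We obtain, for every large dyadic $N$ and all $n\ge N^2$,
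\begin{equation}\label{chain}
S_n(\psi_N-\bar R_N)\le Cn^{(1+\alpha)/2}.
\end{equation}

Let $W=(1+L)^{-1-\alpha/2}$, which is positive and integrable. Define the invariant set
\[
B=\Big\{\limsup_{n\to\infty}n^{-(1+\alpha)/2}S_nW=\infty\Big\}.
\]

\begin{lem}\label{lB}
$\mu(B)<\infty$.
\end{lem}
\begin{proof}
On $B$ we have $S_nW\to\infty$. By Hopf's ratio ergodic theorem \cite[Section 2.2]{A}, for $f\in L^1(\mu)$ the ratio $S_nf/S_nW$ converges almost everywhere on $B$, to a function $f^*$ with $\int_Bf^*W\,d\mu=\int_Bf\,d\mu$. For $f=\psi_N-\bar R_N$, the bound \eqref{chain} gives $f^*\le0$. Hence
\[
\int_B\psi_N\,d\mu\le\int_B\bar R_N\,d\mu .
\]
Suppose that $\mu(B\cap\{L\le r\})\le Cr^\gamma$ for all $r\ge1$, with $0\le\gamma\le1$. This is true for $\gamma=1$. Then, with $Y=N^{1-\alpha}$,
\[
\mu(B\cap\{Y\le L\le2Y\})\le CY\big(N^{\gamma-1-\alpha/6}+N^{\alpha-4/3}\big)\le C\big(Y^{\gamma-\alpha/6}+Y^{-1/3}\big).
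\]
These intervals of levels cover all large levels. So we may replace $\gamma$ by $\max(\gamma-\alpha/7,0)$. After finitely many steps we reach $\gamma=0$.
\end{proof}

Outside $B$ we have $S_nW=o(n)$, so the orbit is unbounded. By \cite[Theorem 4(a)]{DD1}, for a hyperbolic wall the orbits with $|v|\to\infty$ have measure zero. This proves part (a) of Definition~\ref{ddiff}.

A dispersing model which is regular at infinity is ergodic, by the Main Theorem of \cite{DD2}. In that case $\mu(B)=0$, since $B$ is invariant and has finite measure.

\subsection{The invariance principle}
Let $\mathcal S_N$ be the event that $L_t<N^{1-3\alpha}$ for more than $N^{2-\alpha}$ times $t<N^2$. The number of such times is at most $CN^{(1-3\alpha)(1+\alpha/2)}S_{N^2}W$. So a point outside $B$ belongs to only finitely many $\mathcal S_N$, and
\begin{equation}\label{slowB}
\limsup_N\mu(\Pi\cap\mathcal S_N)\le\mu(\Pi\cap B).
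\end{equation}
Let $Z_N\in C[0,1]$ be the linear interpolation of $t/N^2\mapsto L_t/N$. Let $\Phi$ be a Lipschitz function on $C[0,1]$ with $|\Phi|\le1$. Off $\mathcal S_N$ we have $\kappa_t=t+O(N^{2-\alpha})$. Reflected Brownian motion started at $0$ has the law of $|\beta|$, so Proposition~\ref{pbm} gives
\begin{equation}\label{ann}
\Big|\int_{\{y_0\in\Pi\}}\Phi(Z_N)\,d\bP-\mu(\Pi)\,E\Phi(\sigma_N|\beta|)\Big|\le2\,\bP(\{y_0\in\Pi\}\cap\mathcal S_N)+o(1).
\end{equation}

We now remove the average over the active coefficients. Let $\Phi_N$ be any function of $L_0,\dots,L_{N^2}$ bounded by $1$. Changing one $\zeta_I$ affects only the orbits that touch $I$. By \eqref{touch}, it changes $\int_\Pi\Phi_N\,d\mu$ by at most $CN^8\delta$. By the Efron--Stein inequality \cite{ES}, the variance of a function of independent variables is at most the sum of the squares of its oscillations in each variable. So the variance of this integral is at most $CN^{16}\delta$. By Borel--Cantelli, almost surely
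\begin{equation}\label{conc}
\Big|\int_\Pi\Phi_N\,d\mu-\int_{\{y_0\in\Pi\}}\Phi_N\,d\bP\Big|\le\frac1N\quad\text{for all large dyadic }N .
\end{equation}

Apply \eqref{conc} to $\Phi(Z_N)$ and to the indicator of $\mathcal S_N$. Let $\Phi$ range over a countable family that determines weak convergence, and $\Pi$ over a countable generating family of rectangles. Since $\sigma$ is continuous, $\sigma_N\to\sigma=\sigma(\Delta(\ell_\omega))$. From \eqref{slowB} and \eqref{ann} we get, almost surely,
\[
\limsup_N\Big|\int f\,\Phi(Z_N)\,d\mu-E\Phi(\sigma|\beta|)\int f\,d\mu\Big|\le2\int_Bf\,d\mu
\]
for $f=1_\Pi$. This extends to nonnegative linear combinations, and then by density to all nonnegative $f\in L^1(\mu)$.

Taking $f=d\nu/d\mu$ with $\nu(B)=0$, we find that $Z_N\to\sigma|\beta|$ in law along dyadic $N$. Convergence for all time scales and on all compact intervals follows by Brownian scaling, after passing to subsequences along which the ratio to a dyadic scale converges. By \eqref{level}, this proves part (b).

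\subsection{The mean energy}
Let $Z_N^*=\max Z_N$. Since $\mathcal X\le L_0+2\sigma_N\max|\beta|$, Proposition~\ref{pbm} gives
\[
\int_{\{y_0\in\Pi\}}\min(Z_N^*,N^{1/20})^4\,d\bP\le C+CN^{1/5}N^{-1/2}.
\]
By \eqref{conc}, the same integral with respect to $\mu$ is almost surely bounded in $N$. By Lemma~\ref{lslow}, $Z_N^*\le N^{1/20}$ outside a subset of $\Pi$ of measure $N^{-20}$. Also $Z_N^*\le CN$ on $\Pi$. Hence $\int_\Pi(Z_N^*)^4\,d\mu$ is bounded.

It follows that $J(t)^2/t$ is uniformly integrable for every $\nu$ as in part (c). Outside $B$ it converges in law to $D^2\beta_1^2$, by part (b). On $B$ it tends to $0$ in probability, because $B$ carries a finite invariant measure. This proves part (c), and completes the proof of both theorems.\qed

\section{Open problems}\label{s7}
(I) We have not shown that $F$ is ergodic on the complement of $B$ for non-dispersing walls. Ergodicity would be the natural starting point for the statistics of returns to bounded energies, which is the second half of Problem (II) of \cite{DD2}.

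(II) The Main Theorem does not decide whether a given non-convex wall is diffusive. The perturbations used here are not analytic, so the concave parabola itself remains open.

(III) If the wall velocity has several jumps per period, the limiting map is in general quasi-periodic in $p$. Section~\ref{s4} is not sensitive to the number of jumps, but Proposition~\ref{pmom} would have to be replaced by a homogenization result.

\appendix
\section{Regularity at infinity}\label{app}
\begin{lem}
If $\Delta\notin[0,4]$ is transcendental, then $\cC_K\le4$ for all $K$.
\end{lem}
\begin{proof}
Put $\varkappa=2-\Delta$. On a cell, $x_{k+1}=\varkappa x_k-x_{k-1}-n_k$ with $n_k\in\Z$. For a given initial point, the symbol $i_k$ is determined by the previous ones unless $x_k=\pm\frac12$, in which case there are two choices. It thus suffices to show that no sequence takes the values $\pm\frac12$ three times.

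Suppose that this happens at the times $-r<0<s$, after shifting the indices. Let $P_k$ be the monic polynomials defined by $P_{-1}=0$, $P_0=1$ and $P_{k+1}=\varkappa P_k-P_{k-1}$. Solving the recursion gives
\[
P_{s-1}\,x_1=x_s+P_{s-2}\,x_0+\sum_{k=1}^{s-1}P_{s-1-k}\,n_k .
\]
So $x_1$ is the value at $\varkappa$ of a rational function with rational coefficients which is bounded at infinity. The same is true of $x_{-1}$. But $x_1+x_{-1}=\pm\varkappa/2-n_0$. As $\varkappa$ is transcendental, this is an identity between rational functions, and its right side is unbounded. This is a contradiction.
\end{proof}

For $\Delta<0$, the lemma is a variant of the result of \cite[Appendix A]{DD2}.

\end{document}
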